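\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,url}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Stab}{Stab}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
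\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hyperelliptic curves with rational $2$-torsion]{Almost all hyperelliptic curves with rational $2$-torsion and no rational Weierstrass point have no rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $g \ge 2$. Consider the hyperelliptic curves of genus~$g$ over~$\Q$ that have no rational Weierstrass point and whose Jacobian has a rational point of order~$2$, ordered by height. We show that $100\%$ of them have empty $2$-Selmer set, and hence no rational point. A positive proportion have points everywhere locally, so almost all of those violate the Hasse principle, with a Brauer--Manin obstruction. The result is unconditional and uses no information on Mordell--Weil groups. In contrast to the theorems of Bhargava and of Poonen and Stoll, density one is reached without letting the genus grow.
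\end{abstract}

\maketitle

\section{Introduction}

Suppose we want to find the rational points on a hyperelliptic curve
\[ C_F \colon z^2 = F(x,y), \]
where $F \in \Z[x,y]$ is a binary form of degree $2g+2 \ge 6$ that is squarefree over~$\Q$, and suppose that a search has produced none. There are three standard things to try, in increasing order of difficulty.
\begin{enumerate}[1.]\addtolength{\itemsep}{3pt}
\item Check whether $C_F$ has points over all completions of~$\Q$. For most curves it does~\cite{PS99}.
\item Compute the $2$-Selmer set $\Sel_2 C_F$, that is, the set of $2$-coverings of~$C_F$ with points everywhere locally~\cite{BS}. If it is empty, then so is $C_F(\Q)$.
\item Find generators of the Mordell--Weil group of the Jacobian~$J_F$, and apply the Mordell--Weil sieve or Chabauty's method.
\end{enumerate}
The first two steps are finite computations, whereas no method is known to carry out the third in general. In~\cite{Sto17}, Stoll shows that Selmer data can often replace the Mordell--Weil group even when the curve has rational points, and that the chances of success improve as the genus grows. This raises the question whether Selmer data can suffice for \emph{almost all} curves of a \emph{fixed} genus.

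Behind this lies the expectation that in a large family of curves of genus at least~$2$, the members with a rational point that is not forced by the family have density zero; see~\cite{PV,Sto09}. Bhargava~\cite{Bha} proved that Step~2 succeeds for a proportion $1-o(2^{-g})$ of all curves~$C_F$, and for more than half of the everywhere locally soluble ones when $g=2$; see also~\cite{BGW}. For curves with a rational Weierstrass point, Poonen and Stoll~\cite{PS14}, building on~\cite{BG}, proved that the proportion with just one rational point is positive for $g \ge 3$ and tends to~$1$ with~$g$. The case $g=2$ is treated in~\cite{RT}, and curves with a marked non-Weierstrass point in~\cite{SW}. For any fixed genus, each of these results leaves a positive proportion of the curves undecided.

We prove the density zero statement, in every genus, for the family in which the Jacobian has a rational point of order~$2$ and no rational point on the curve is forced. Write $H(F)$ for the largest absolute value of a coefficient of~$F$. Let $\calT_g(X)$ be the set of forms~$F$ as above such that $H(F) \le X$, $J_F(\Q)[2] \neq 0$, and $C_F$ has no rational Weierstrass point.

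\begin{theorem} \label{T:torsion}
Fix $g \ge 2$. The proportion of $F \in \calT_g(X)$ with $\Sel_2 C_F = \emptyset$ tends to~$1$ as $X \to \infty$. In particular, $100\%$ of these curves have no rational point.

The proportion of $F \in \calT_g(X)$ such that $C_F$ is everywhere locally soluble has positive lower limit. So $100\%$ of the everywhere locally soluble curves in the family violate the Hasse principle, and the violation is explained by the Brauer--Manin obstruction.
\end{theorem}

Thus the conjecture that the Brauer--Manin obstruction is the only obstruction to rational points on curves (see~\cite{Poo,Sto07}) holds for $100\%$ of this family. Almost all forms in~$\calT_g(X)$ have a quadratic factor of small height, and we deduce Theorem~\ref{T:torsion} from the following quantitative result.

\begin{theorem} \label{T:main}
Fix $g \ge 2$ and a quadratic form $q \in \Z[x,y]$ that is irreducible over~$\Q$. The number of forms $f \in \Z[x,y]$ of degree~$2g$ with $H(f) \le X$, such that $qf$ is squarefree and $\Sel_2 C_{qf} \neq \emptyset$, is
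\[ O_{g,q}\bigl(X^{2g+1} (\log X)^{-1/22}\bigr). \]
\end{theorem}

For each~$q$, the family $z^2 = q(x,y) f(x,y)$ dominates the moduli space of hyperelliptic curves. For example, $z^2 = (x^2+y^2) f(x,y)$ with $f$ quartic gives all complex curves of genus~$2$.

The heuristic reason for the theorem is as follows. At a large prime~$p$ that divides $\disc F$ at most once, the points of the curve give all unramified local descent classes~\cite[\S4]{BS}, so such a prime cannot tell the curve from the torsor under~$J_F$ that contains it. But at a typical prime dividing the resultant of $q$ and~$f$, the special fiber of a regular model has two components, one of genus~$g-1$ and one rational. When $g \ge 2$, the points on the rational component miss, on average, a definite share of the classes belonging to that component. The number of prime factors of the resultant is usually large, so we expect that no global class survives.

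To turn this into a proof, we use Bhargava's idea of attaching integral pencils of quadrics to Selmer elements~\cite{Bha}, which we recall in Section~\ref{S:pencils}. Two difficulties arise. First, our pencils are too numerous: we can bound their average number per curve only by $O(\log X)$. In Section~\ref{S:weights} we show that a single Selmer element produces many of them, and we define weights that record both this multiplicity and the effect of the rational component. Second, our pencils lie on a subvariety of codimension~$2$, and we must count them all the way into the cusps without losing even one logarithm. We do this in Section~\ref{S:count} by viewing a pencil as a singular symmetric matrix over a quadratic field. Sorting such matrices by their image goes back to Eskin and Katznelson~\cite{EK}; over~$\Z$, their method was combined with orbit counting in~\cite{BSW}. We reduce the analysis of all cusps to one inequality in four integers. Theorems \ref{T:main} and~\ref{T:torsion} are proved in Sections \ref{S:proof} and~\ref{S:torsion}.

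We do not settle the density question for the family of all hyperelliptic curves, nor for curves with a rational Weierstrass point; see Remark~\ref{R:limits}. For the statistics of isogeny Selmer groups in a family with two rational Weierstrass points, see~\cite{Oll}.

\section{From the Selmer set to integral pencils} \label{S:pencils}

Throughout, $g \ge 2$ is fixed, and we set
\[ N = 2g+2, \qquad m = N-1 = 2g+1. \]
We identify symmetric matrices with symmetric bilinear forms and write $\sim$ for equality up to a nonzero square. If $S$ is a symmetric form over a field, then $\Delta(S)$ denotes the square class of the determinant of the form induced by~$S$ on the quotient by its kernel. Suppose that $S$ is nondegenerate, that $\Theta$ is a self-adjoint operator with characteristic polynomial~$\chi$, and that $e$ is an eigenvector for a simple eigenvalue~$\tau$. Splitting off~$e$, we see that
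\begin{equation} \label{E:Delta}
 \Delta\bigl(S((\tau - \Theta)\,\cdot\,,\,\cdot\,)\bigr) \sim \det(S)\, S(e,e)\, \chi'(\tau).
\end{equation}

A \emph{pencil} over a ring~$\calR$ is a matrix $\Pi(x,y) = xA+yB$, where $A$ and~$B$ are symmetric $N \times N$ matrices over~$\calR$. Its \emph{invariant form} is $(-1)^{g+1} \det \Pi(x,y)$. The group $\SL_N^{\pm}(\calR)$ of matrices of determinant~$\pm 1$ acts by $\Pi \mapsto \gamma \Pi \gamma^\top$ and preserves the invariant form.

\begin{definition}
Let $\ell \in \calR[x,y]$ be a linear form. A pencil~$\Pi$ is \emph{$\ell$-pointed} if the following holds for every homomorphism from~$\calR$ to a field~$k$ of characteristic $\neq 2$: whenever $(x,y) \in k^2$ satisfies $\det \Pi(x,y) = 0$ and $\ell(x,y) \neq 0$, the matrix $\Pi(x,y)$ has rank $N-1$ and $\Delta(\Pi(x,y)) \sim \ell(x,y)$. A pencil over~$\F_p$ is \emph{pointed} if it is $\ell$-pointed for some $\ell \neq 0$.
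\end{definition}

The results of this section are variants of results in~\cite{Bha} and~\cite{Woo}. We give proofs, since we need to keep track of this property.

\begin{lemma} \label{L:point}
Let $\calR$ be $\Z_p$ or~$\R$, and let $F$ be a nonzero form of degree~$N$ over~$\calR$. Suppose that $a, c \in \calR$ generate the unit ideal and that $F(a,c) = z^2$ with $z \in \calR$. Then there is a $(cx-ay)$-pointed pencil over~$\calR$ with invariant form~$F$. If $\calR = \R$, its coefficients can be taken to be $O(H(F)^{1/N})$.
\end{lemma}

\begin{proof}
After a substitution in~$\SL_2(\calR)$ we have $(a,c) = (0,1)$. Write $F = z^2 y^N + xF^*$ and $F^* = \sum_{i=0}^g \ell_i x^{2i} y^{2g-2i}$ with linear forms~$\ell_i$. Define $\Pi$ on a basis $e_0, \dots, e_g, e'_1, \dots, e'_g, e''$ by
\[ \Pi(e_i,e_i) = \ell_i, \quad \Pi(e'_i,e_{i-1}) = x, \quad \Pi(e'_i,e_i) = -y, \quad \Pi(e'',e_0) = zy, \quad \Pi(e'',e'') = -x, \]
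with all entries not determined by these and by symmetry equal to zero. Over a field in which $x \neq 0$, replace $e_g$ by $e = \sum_i x^i y^{g-i} e_i$; this base change has determinant~$x^g$. The $e'_i$ are orthogonal to each other and to $e$ and~$e''$, and their pairing with $e_0, \dots, e_{g-1}$ has determinant~$x^g$. So $\Pi(x,y)$ is the orthogonal sum of $g$ hyperbolic planes and a plane with the same Gram matrix as $e, e''$, namely
\[ \begin{pmatrix} F^* & zy^{g+1} \\ zy^{g+1} & -x \end{pmatrix}, \]
and $\det \Pi = (-1)^{g+1} F$. At a zero of~$F$ with $x \neq 0$, the rank is $N-1$ and $\Delta \sim (-1)^{g+1} x$. Since $N$ is even, $(-1)^{g+1}\Pi$ is as required.

Over~$\R$, scaling $(a,c)$ or~$\Pi$ by a positive number does not affect pointedness. So we can assume that $a^2+c^2 = 1$ and $H(F) = 1$, and take the substitution to be a rotation. Then all coefficients are bounded.
\end{proof}

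\begin{lemma} \label{L:orbits}
Let $k$ be a field of characteristic zero, let $F$ be a squarefree form of degree~$N$ over~$k$ with $F_0 = F(1,0) \neq 0$, and set $E = k[x]/\langle F(x,1) \rangle = k[\theta]$. The map $\Pi \mapsto \Delta(\Pi(\theta,1))$, computed in each factor of~$E$, is a bijection from the set of $\SL_N^\pm(k)$-orbits of pencils with invariant form~$F$ to the set of $\delta \in E^\times/E^{\times 2}$ with $\Nm \delta \sim F_0$. The stabilizer of such a pencil in~$\GL_N(k)$ has order at most~$2^N$.
\end{lemma}

\begin{proof}
The operator $-A^{-1}B$ is self-adjoint for~$A$ and has characteristic polynomial $\chi = F(x,1)/F_0$. It makes $k^N$ a free $E$-module of rank~$1$. So the pencil is isomorphic to
\[ (u,u') \longmapsto \Tr_{E/k}\bigl(\beta (x - \theta y) u u'\bigr) \]
for some $\beta \in E^\times$ that is unique up to squares, and its automorphism group is $E^\times[2]$. For an arbitrary~$\beta$, this formula defines a pencil with $\det A \sim \Nm(\beta) \disc(\chi) = (-1)^{g+1} \Nm(\beta\chi'(\theta))$. It therefore has invariant form~$F$ in a suitable basis if and only if $\Nm(\beta\chi'(\theta)) \sim F_0$. In this case $\Delta(\Pi(\theta,1)) \sim (-1)^{g+1} F_0\, \beta \chi'(\theta)$ by~\eqref{E:Delta}. Scalars have square norm, so the claim follows.
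\end{proof}

\begin{proposition} \label{P:integral}
Let $F \in \Z[x,y]$ be squarefree of degree~$N$ with $F(1,0) \neq 0$ and $\Sel_2 C_F \neq \emptyset$. Let $\calP$ be a finite set of odd primes. Then there is a pencil over~$\Z$ with invariant form~$F$ that is pointed modulo every $p \in \calP$ and is $\SL_N^\pm(\R)$-equivalent to a pencil with coefficients $O(H(F)^{1/N})$.
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{L:orbits} with $k = \Q$. By \cite[\S\S2--3]{BS}, there is $\delta \in E^\times$ with $\Nm\delta \sim F_0$ such that for every $p \le \infty$ there is $(a_p,c_p) \in \Q_p^2$ with
\[ F(a_p,c_p) \in \Q_p^{\times 2} \qquad\text{and}\qquad \delta \sim c_p \theta - a_p \quad\text{in } E \otimes \Q_p. \]
(The local descent map is locally constant, so Weierstrass points can be avoided, and scalars have been absorbed in $(a_p,c_p)$.) For finite~$p$, let $d_p$ be the smaller of the valuations of $a_p$ and~$c_p$. If $p \nmid F_0 \disc F$, then $E \otimes \Q_p$ is unramified and $p^{-d_p}(c_p\theta - a_p)$ is a unit in one of its factors. So $d_p$ is even for almost all~$p$. We multiply $\delta$ and all $(a_p,c_p)$ by the product of the primes with $d_p$ odd. After rescaling by squares, we can then assume that $d_p = 0$ for all finite~$p$.

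Let $\Pi$ be a rational pencil corresponding to~$\delta$. By Lemma~\ref{L:orbits}, it is equivalent over each completion to the pencil that Lemma~\ref{L:point} attaches to $(a_p,c_p)$. For finite~$p$ this gives a lattice $\Lambda_p \subset \Q_p^N$, of the same volume as~$\Z_p^N$, on which $\Pi$ is integral with pointed reduction. Replace $\Lambda_p$ by~$\Z_p^N$ at all $p \notin \calP$ at which $\Pi$ is already integral. The $\Lambda_p$ are then the completions of a lattice of covolume~$1$ in~$\Q^N$, and we express $\Pi$ in a basis of this lattice.
\end{proof}

\section{Weights at the primes dividing the resultant} \label{S:weights}

We now fix~$q$. Until the end of Section~\ref{S:proof}, implied constants may depend on $g$ and~$q$, and $X$ is large. Let $K$ be the quadratic field that splits~$q$, with ring of integers $\calO = \Z + \Z\omega$; a bar denotes conjugation. Fix a nonzero $(x_0,y_0) \in \calO^2$ with $q(x_0,y_0) = 0$. Up to a constant factor, the resultant of $q$ and~$f$ is
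\[ \rho(f) = \Nm f(x_0,y_0). \]
We set $L = \log X$ and
\[ \calP = \{p : L < p \le X^{1/4},\ p \text{ splits in } K\}. \]
For $p \in \calP$, the two embeddings $\iota_1, \iota_2 \colon \calO \to \Z_p$ send $(x_0,y_0)$ to a basis $P_1, P_2$ of~$\Z_p^2$, and $q(xP_1+yP_2)$ is a unit times~$xy$. We will use repeatedly that the sum of $1/p$ over the split primes $p \le Q$ is $\frac12 \log\log Q + O(1)$.

We need an upper bound sieve in the following form.

\begin{lemma} \label{L:sieve}
Fix $n \ge 1$ and $c \ge 1$. Let $Q \ge 2$ and let $\calQ$ be a set of primes in $(2c, Q]$. For $p \in \calQ$, let $w_p \colon \F_p^n \to [0,1]$ have mean~$\bar{w}_p$ and be equal to~$1$ outside a set of density at most~$c/p$. If $I \subset \R^n$ is a product of intervals of length at least~$Q^{1/c}$, then
\[ \sum_{u \in I \cap \Z^n} \prod_{p \in \calQ} w_p(u) \ll_{n,c} \vol(I) \prod_{p \in \calQ} \bar{w}_p. \]
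\end{lemma}

\begin{proof}
Both sides are linear in each~$w_p$, and $w_p$ is the average over $0<t<1$ of the indicator functions of $\{w_p > t\}$. So we can assume that $w_p$ is the indicator function of a set of density $1 - \epsilon_p$, with $\epsilon_p \le c/p$. The large sieve~\cite[\S12.1]{Ser}, applied to cubes of side~$Q^{1/c}$, bounds the sum by $O(\vol(I)/\Sigma)$, where
\[ \Sigma = \sum_{d \le Q^{1/(2c)}} \prod_{p \mid d} \frac{\epsilon_p}{1-\epsilon_p} \]
and $d$ runs through products of distinct primes in~$\calQ$. Form a random~$d$ by including each $p \in \calQ$ with $p \le Q^\eta$ independently with probability~$\epsilon_p$. The mean of $\log d$ is $O(c \eta \log Q)$. If $\eta$ is small in terms of~$c$, then $d \le Q^{1/(2c)}$ with probability at least~$\frac12$. Hence $\Sigma \ge \frac12 \prod_{p \in \calQ,\, p \le Q^\eta} (1-\epsilon_p)^{-1} \gg \prod_{p \in \calQ} (1-\epsilon_p)^{-1}$.
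\end{proof}

Let $\nu(f)$ be the number of $p \in \calP$ with $p > \exp(L^{1/4})$ that divide~$\rho(f)$. We say that a form $f \in \Z[x,y]$ of degree~$2g$ with $H(f) \le X$ is \emph{good} if
\begin{enumerate}[\upshape(1)]
\item $qf$ is squarefree and $f(1,0) \neq 0$,
\item $p^2 \nmid \rho(f)$ for all $p \in \calP$, and
\item $2^{\nu(f)} \ge L^{5/16}$.
\end{enumerate}

\begin{corollary} \label{C:good}
All but $O(X^m L^{-1/16})$ forms of degree~$2g$ and height at most~$X$ are good.
\end{corollary}

\begin{proof}
Condition~(1) fails only on a hypersurface. For $p \in \calP$, the linear map $f \mapsto (f(P_1), f(P_2))$ is surjective modulo~$p^2$, and $\rho(f) = f(P_1) f(P_2)$. So (2) fails for $\ll \sum_{p > L} X^m/p^2 \ll X^m/L$ forms, and the condition $p \mid \rho(f)$ has density $2/p - 1/p^2$. Lemma~\ref{L:sieve} now gives $\sum_f 2^{-\nu(f)} \ll X^m L^{-3/8}$. Thus (3) fails for $O(X^m L^{-1/16})$ forms.
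\end{proof}

A pencil~$\Pi$ over~$\Z$ is \emph{good} if its invariant form is $qf$ with $f$ good. Then $(x_0:y_0)$ is a simple root of $\det \Pi$. It follows that
\[ M = \Pi(x_0,y_0) \]
has a one-dimensional kernel $Kv$, and that $A(v,v)$ and $B(v,v)$ are not both zero. The matrix~$M$ determines~$\Pi$. The vectors $v$ and~$\bar{v}$ are independent, since otherwise all members of the pencil would be singular.

For $p \in \calP$ and $i = 1,2$, put $M_i = \iota_i(M) = \Pi(P_i)$, and let $v_i \in \Z_p^N$ be a primitive vector in its kernel. We set
\begin{equation} \label{E:alpha}
 \alpha_1 = M_2(v_1,v_1), \qquad \alpha_2 = M_1(v_2,v_2), \qquad \mu_i = \det\bigl(M_i \text{ on } \Z_p^N/\Z_p v_i\bigr).
\end{equation}
The coefficient of~$y$ in $\det(M_1+yM_2)$ is a unit times $\alpha_1\mu_1$, and it is also a unit times~$f(P_1)$. The same holds with the indices exchanged, so
\begin{equation} \label{E:factor}
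 \alpha_1 \alpha_2 \mu_1 \mu_2 \in \rho(f)\, \Z_p^\times.
\end{equation}
Since $f$ is good, at most one of the four factors is divisible by~$p$, and none by~$p^2$. In particular, $v_1$ and~$v_2$ are independent modulo~$p$, for otherwise $p$ would divide both $\alpha_1$ and~$\alpha_2$.

Given independent $v_1, v_2 \in \F_p^N$, let $\Omega_p$ be the space of pairs $(M_1,M_2)$ of symmetric matrices over~$\F_p$ with $M_1 v_1 = M_2 v_2 = 0$. Define $\alpha_i$ and~$\mu_i$ as in~\eqref{E:alpha}, and define a function on~$\Omega_p$ by
\[ w_p = \begin{cases} \frac12 & \text{if $\alpha_1\alpha_2 = 0$,} \\ 0 & \text{if $\alpha_1\alpha_2 \neq 0$, $\mu_1\mu_2 = 0$ and $xM_1+yM_2$ is not pointed,} \\ 1 & \text{otherwise.} \end{cases} \]
The \emph{weight} of a good pencil is $w(\Pi) = \prod_{p \in \calP} w_p(M_1,M_2)$. It is invariant under $\Gamma = \GL_N(\Z)$.

\begin{lemma} \label{L:lower}
Let $f$ be good and assume that $\Sel_2 C_{qf} \neq \emptyset$. Then there is a set of $\Gamma$-orbits of integral pencils with invariant form~$qf$ whose weights add up to at least~$2^{-N}$, and each of which is $\SL_N^\pm(\R)$-equivalent to a pencil with coefficients $O(X^{1/N})$.
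\end{lemma}

\begin{proof}
Take $\Pi$ as in Proposition~\ref{P:integral}. Then $w_p \in \{\frac12, 1\}$ for all $p \in \calP$. At each prime with $w_p = \frac12$ we construct a second lattice, a neighbor of~$\Z_p^N$ in the sense of Kneser~\cite{Kne}.

Say $p \mid \alpha_1$. Then $p^2 \nmid \alpha_1$ and $p \nmid \mu_2$, so the linear form $M_2(v_1,\cdot)$ is nonzero modulo~$p$. Choose $u \in \Z_p^N$ with $2 M_2(v_1,u) \equiv -\alpha_1/p \bmod p$, and set
\[ \Lambda^0 = \{u' \in \Z_p^N : p \mid M_2(v_1,u')\}, \qquad e = p^{-1} v_1 + u, \qquad \Lambda' = \Lambda^0 + \Z_p e. \]
Then $\Lambda^0$ has index~$p$ in both $\Z_p^N$ and~$\Lambda'$. The form $M_1$ is integral on~$\Lambda'$, because $M_1 v_1 = 0$. The form $M_2$ is integral on~$\Lambda'$ by the definition of~$\Lambda^0$ and the choice of~$u$. Hence $\Pi$ is integral on~$\Lambda'$. The vector $v_1$ lies in~$\Lambda'$, and it is primitive there, since $\alpha_1/p^2 \notin \Z_p$. So the pencil on~$\Lambda'$ has the same~$\alpha_1$, and again $w_p = \frac12$.

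If there are $k$ such primes, we obtain $2^k$ lattices of covolume~$1$ in~$\Q^N$, each giving an integral pencil of weight~$2^{-k}$. Two of them give the same $\Gamma$-orbit only if they differ by a rational automorphism of~$\Pi$. By Lemma~\ref{L:orbits}, there are at most $2^N$ of these.
\end{proof}

\begin{lemma} \label{L:mean}
Let $p$ be a large prime.
\begin{enumerate}[\upshape(1)]
\item On the subset of~$\Omega_p$ where $\alpha_1$ and~$\alpha_2$ have given nonzero values, the mean of~$w_p$ is at most $1 - \frac{11}{8p} + O(p^{-2})$.
\item On $\Omega_p$, the mean of~$w_p$ is at most $1 - \frac{19}{8p} + O(p^{-2})$.
\end{enumerate}
In both cases, $w_p = 1$ outside a subset of density $O(1/p)$.
\end{lemma}

\begin{proof}
The pair $(\alpha_1,\alpha_2)$ is uniformly distributed in~$\F_p^2$, so the statements on~$\Omega_p$ follow from those in case~(1). In that case we fix in addition the linear forms $M_2(v_1,\cdot)$ and $M_1(v_2,\cdot)$. Their common kernel is a complement of $\langle v_1,v_2 \rangle$, of dimension~$2g$. The restrictions $S_1, S_2$ of $M_1, M_2$ to it are independent and uniformly distributed, and
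\[ xM_1 + yM_2 = \langle y\alpha_1 \rangle \perp \langle x\alpha_2 \rangle \perp (xS_1+yS_2). \]
We have $w_p = 1$ unless $\det S_1 \det S_2 = 0$, which has probability $O(1/p)$.

Let $\chi(t) = t\,h(t)$ be monic and squarefree of degree~$2g$, and let $j(h)$ be the number of irreducible factors of~$h$. Consider the pairs such that $S_2$ is invertible and $\Theta = S_2^{-1} S_1$ has characteristic polynomial~$\chi$. With $E = \F_p[t]/\langle \chi \rangle$, there are $\#\GL_{2g}(\F_p)/\#E^\times$ choices of~$\Theta$. Given~$\Theta$, we identify the space with~$E$; the possible~$S_2$ are then the forms $\Tr(\beta u u')$ with $\beta \in E^\times$. So these pairs have probability $p^{-2g}(1+O(1/p))$.

Suppose that such a pair gives an $\ell$-pointed pencil with $\ell \neq 0$. As $M_1$ has rank $N-2$, we must have $\ell = \lambda y$. Evaluating at $(x,y) = (0,1)$ shows that $\lambda \sim \alpha_1 \det S_2$. Now let $\tau$ be a root of~$h$. Evaluating at $(-1,\tau)$ and using~\eqref{E:Delta}, we obtain
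\[ \lambda\tau \sim -\tau \alpha_1 \alpha_2 \det(S_2)\, \beta(\tau) \chi'(\tau), \qquad\text{that is,}\qquad \beta(\tau) \sim -\alpha_2 \chi'(\tau) \quad\text{in } \F_p(\tau). \]
This prescribes the square class of~$\beta$ in $j(h)$ factors of~$E$. So $w_p = 0$ for a proportion at least $1 - 2^{-j(h)}$ of these pairs.

There are $p^{2g-1}(1+O(1/p))$ choices of~$h$. Up to $O(1/p)$, the number $j(h)$ is distributed like the number of cycles of a random permutation of $2g-1$ letters. So the mean of $2^{-j(h)}$ is $\kappa + O(1/p)$, where
\[ \kappa = \prod_{i=1}^{2g-1} \Bigl(1 - \frac{1}{2i}\Bigr) \le \frac12 \cdot \frac34 \cdot \frac56 = \frac{5}{16}. \]
Exchanging the indices $1$ and~$2$ gives a disjoint set of pairs with the same properties. Therefore $w_p = 0$ with probability at least $2(1-\kappa)/p - O(p^{-2})$, and $2(1-\kappa) \ge 11/8$.
\end{proof}

\section{Counting pencils with a singular member} \label{S:count}

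Let $G = \SL_N^\pm(\R)$, with a fixed Haar measure, and put $Y = X^{1/N}$. Let $\calB$ be the set of real pencils with coefficients of absolute value at most $c_1 Y$, where $c_1$ is a large constant. For $\gamma \in G$, let $S(\gamma)$ be the sum of $w(\Pi)$ over all good~$\Pi$ such that $\gamma\Pi\gamma^\top \in \calB$. Unfolding gives
\[ \int_{G/\Gamma} S(\gamma)\,d\gamma = \sum_{\Pi \bmod \Gamma} \frac{w(\Pi)}{\#\Stab_\Gamma \Pi} \vol\{\gamma \in G : \gamma\Pi\gamma^\top \in \calB\}. \]
For the orbits in Lemma~\ref{L:lower}, the set on the right contains a translate of a fixed neighborhood of the identity. Hence
\begin{equation} \label{E:unfold}
 \#\{f \text{ good} : \Sel_2 C_{qf} \neq \emptyset\} \ll \int_{G/\Gamma} S(\gamma)\,d\gamma.
\end{equation}

We split the integral according to the shapes of two lattices. Consider a pair $(\gamma,\Pi)$ with $\Pi$ good and $\gamma\Pi\gamma^\top \in \calB$. For $u \in K \otimes \R$, let $|u|$ be the larger of the absolute values of its two complex images. For a column vector $\xi \in (K \otimes \R)^N$, let $\|\xi\|$ be the larger of the lengths of the two complex images of~$\gamma\xi$. Let
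\[ \Xi = \{\xi \in \calO^N : \xi^\top v = 0\} = \calO^N \cap M K^N. \]
This is a saturated submodule of rank~$m$. Choose $\xi_1, \dots, \xi_m \in \Xi$ such that each is of least norm outside the $K$-span of the preceding ones, and choose $\eta_1, \dots, \eta_N \in \Z^N$ in the same way. We let these choices depend only on $\gamma$ and~$\Xi$. The \emph{type} of $(\gamma,\Pi)$ is the pair $(a,b) \in \Z^m \times \Z^N$ of nondecreasing sequences given by
\[ a_i = \bigl\lfloor \log(\|\xi_i\|/\sqrt{Y}) \bigr\rfloor, \qquad b_j = \bigl\lfloor \log(\|\eta_j\|/\sqrt{Y}) \bigr\rfloor. \]
We only consider types that actually occur. By Minkowski's second theorem,
\begin{equation} \label{E:sumb}
 2 \sum_j b_j = -L + O(1).
\end{equation}

\begin{lemma} \label{L:coords}
There is a positive integer~$D$, depending only on $g$ and~$K$, such that $D\,\Xi \subseteq \sum_i \calO \xi_i$ and
\[ D^2 M = \sum_{i,j} u_{ij}\, \xi_i \xi_j^\top, \qquad u_{ij} = u_{ji} \in \calO, \quad |u_{ij}| \ll e^{-a_i-a_j}, \quad \det(u_{ij}) \neq 0. \]
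Similarly, the coefficients of $\eta_i\eta_j^\top$ in $D^2A$ and~$D^2B$ are integers of size $O(e^{-b_i-b_j})$.
\end{lemma}

\begin{proof}
Any $2i-1$ vectors that are independent over~$\Z$ span a $K$-space of dimension at least~$i$. So the successive minima of the $\Z$-lattice~$\Xi$ are comparable with the norms of $\xi_1, \omega\xi_1, \dots, \xi_m, \omega\xi_m$. By Minkowski's second theorem, the product of these norms is at most a constant times the covolume of~$\Xi$. Hence these vectors generate a subgroup of bounded index, which gives~$D$, and they are almost orthogonal:
\[ \Bigl\|\sum_i u_i \xi_i\Bigr\| \gg \max_i |u_i|\, \|\xi_i\| \qquad (u_i \in K \otimes \R). \]
Since $\Xi$ is a direct summand of~$\calO^N$, we have $M \in \Xi \otimes \Xi$, so the $u_{ij}$ are integral. Their determinant is nonzero because $M$ has rank~$m$. The columns of $\gamma M \gamma^\top$ have length $O(Y)$, so the inequality above gives $\|\sum_j u_{ij} \xi_j\| \ll Y/\|\xi_i\|$. Applying it again gives $|u_{ij}| \ll Y/(\|\xi_i\|\,\|\xi_j\|)$. The same argument over~$\Z$ applies to $A$ and~$B$.
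\end{proof}

With $x^+ = \max(x,0)$, we define
\begin{multline*}
 \Phi(a,b) = 2\sum_{i \le j} (-a_i-a_j)^+ + 2\sum_{i,j} (a_i-b_j)^+ \\ - 2\sum_{i<j} |a_i-a_j| - \sum_{i<j} |b_i-b_j| + 2m \sum_j b_j.
\end{multline*}

\begin{lemma} \label{L:type}
Fix a type $(a,b)$ and put $V = \exp\bigl(2\sum_{i \le j} (-a_i-a_j)^+\bigr)$. For given $\gamma$ and~$\Xi$, there are $O(V)$ pencils of this type. If the sum of their weights is at most $\epsilon V$ for all $\gamma$ and~$\Xi$, then the type contributes $O(\epsilon X^m e^{\Phi(a,b)})$ to the integral in~\eqref{E:unfold}.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{L:coords}. We now fix~$\gamma$ and count the possible~$\Xi$. If $\xi = \xi' + \omega\xi''$ with $\xi', \xi'' \in \Z^N$, then $\|\xi'\|, \|\xi''\| \ll \|\xi\|$. So the number of $m$-tuples in~$\calO^N$ whose $i$th member has norm $O(\sqrt{Y} e^{a_i})$ is
\[ \ll \exp\Bigl(2\sum_{i,j} (a_i-b_j)^+\Bigr). \]
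Each~$\Xi$ is the saturated span of $\gg \exp(2\sum_{i<j} |a_i-a_j|)$ such tuples, since we can add to each~$\xi_j$ any combination $\sum_{i<j} u_i \xi_i$ with $u_i \in \calO$ and $|u_i| \le e^{a_j-a_i}$. The number of~$\Xi$ is bounded by the quotient of these two quantities.

Finally, by reduction theory, every $\gamma \in G/\Gamma$ with the given~$b$ has a representative in a Siegel set with diagonal entries comparable to $\sqrt{Y} e^{b_j}$. The formula for the Haar measure in Iwasawa coordinates shows that these~$\gamma$ have measure $\ll \exp(-\sum_{i<j} |b_i-b_j|)$. We multiply the three bounds and use~\eqref{E:sumb}.
\end{proof}

It remains to understand~$\Phi$. For $s>0$, let $[x]_s$ be the sign of~$x$ if $|x| > s$, and $0$ otherwise. Then $x = \int_0^\infty [x]_s\,ds$. Since $x \mapsto [x]_s$ is odd and nondecreasing, $[x]_s \pm [y]_s$ never has the sign opposite to that of $x \pm y$, and it vanishes when $x \pm y$ does. It follows that
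\begin{equation} \label{E:layers}
 \Phi(a,b) = \int_0^\infty \phi(s)\,ds, \qquad\text{where}\quad \phi(s) = \Phi([a]_s,[b]_s).
\end{equation}
The \emph{state} at~$s$ is the quadruple $(r,t,R,T)$ defined by
\[ r = \#\{i : a_i < -s\}, \quad t = \#\{i : a_i > s\}, \quad R = \#\{j : b_j < -s\}, \quad T = \#\{j : b_j > s\}. \]
Evaluating the five sums in~$\Phi$, we find
\begin{align}
 \phi &= 2r(N-t) + 2\bigl(t(N-T) + (m-r)R\bigr) - 2\bigl(t(m-t)+r(m-r)\bigr) \notag \\
 &\qquad - \bigl(T(N-T)+R(N-R)\bigr) + 2m(T-R) \notag \\
 &= 2t(t+1-r) + 2r(r+1-R) + T(N-2-2t+T) - R(N-R) \label{E:phi1} \\
 &= 2(t-T)(1-T) - 2t(r-t) - 2r(R-1-r) - (R-T)(N-R-T). \label{E:phi2}
\end{align}
We call the following four states \emph{neutral}. They all have $t = T = 0$, and $(r,R)$ is
\[ \mathrm{O}\colon (0,0), \qquad \mathrm{I}\colon (m,N), \qquad \mathrm{II}\colon (0,N), \qquad \mathrm{III}\colon (N-2,N-2). \]
In each of them $\phi = 0$. We say that $s$ is \emph{regular} if its distance from all $|a_i|$ and~$|b_j|$ exceeds a sufficiently large constant~$c_2$. The remaining~$s$ form a set of bounded measure.

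\begin{lemma} \label{L:constraints}
The state at a regular~$s$ satisfies the following.
\begin{enumerate}[\upshape(1)]
\item $T \le t \le r \le R$, $\;r+t \le m$, $\;R+T \le N$ and $2t \le N-2$.
\item If $r = R \ge 1$, then $T < R \le N-2$ and $2t \le N-4$. Moreover, $\xi_i^\top \bar{v} = 0$ for $i \le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$, $Z'$, $W$ and~$W'$ be the annihilators in~$K^N$, for the standard dot product, of
\[ \{\eta_1,\dots,\eta_{N-T}\}, \quad \{\eta_1,\dots,\eta_R\}, \quad \{\xi_1,\dots,\xi_{m-t}\} \quad\text{and}\quad \{\xi_1,\dots,\xi_r\}. \]
Their dimensions are $T$, $N-R$, $t+1$ and $N-r$. Clearly $r+t \le m$ and $R+T \le N$, so $Z \subseteq Z'$ and $v \in W \subseteq W'$. If $a_i > s$ and $a_j \ge -s$, then $a_i+a_j > 2c_2$, so the algebraic integer~$u_{ij}$ is zero by Lemma~\ref{L:coords}. The same argument applies to $A$ and~$B$. Thus
\[ M(W,W') = 0 \qquad\text{and}\qquad A(Z,Z') = B(Z,Z') = 0. \]
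A vector in~$\calO^N$ whose norm is less than a small constant times $\|\eta_{k+1}\|$ lies in the $K$-span of $\eta_1, \dots, \eta_k$. As $s$ is regular, this gives $Z \subseteq W$ and $Z' \subseteq W'$.

The second inclusion shows that $r \le R$. Since $v$ is not isotropic for both $A$ and~$B$, it does not lie in~$Z$, so the first inclusion shows that $T \le t$. The form~$M$ is nondegenerate on $K^N/Kv$, where the images of $W$ and~$W'$ are orthogonal. So $t + (m-r) \le m$, that is, $t \le r$. Then $2t \le m$, and $m$ is odd. This proves~(1).

For~(2), we note that if $0 \neq U \subseteq U'$ are subspaces that are orthogonal for the whole pencil, then
\begin{equation} \label{E:stable}
 \dim U + \dim U' < N.
\end{equation}
Indeed, if the sum exceeds~$N$, then $\det \Pi = 0$. If it equals~$N$, then $\det \Pi$ is divisible by the square of the determinant of the pairing between $U$ and~$K^N/U'$. Both are impossible, since $qf$ is squarefree.

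Assume that $r = R \ge 1$. Then $T < R$: this is trivial if $T = 0$, and follows from~\eqref{E:stable} for $Z \subseteq Z'$ otherwise. The space $W' = Z'$ is defined over~$\Q$, so it contains both $v$ and~$\bar{v}$. This gives $R \le N-2$ and the last claim. Finally, $W \cap \overline{W} \subseteq Z'$ is orthogonal to~$Z'$ for $M$ and~$\overline{M}$, hence for the whole pencil. Its dimension is at least $2t+2-(N-R)$. If $2t+2 \ge N$, then this is at least~$R$, contradicting~\eqref{E:stable}. So $2t \le N-4$.
\end{proof}

\begin{lemma} \label{L:inequality}
If $s$ is regular and the state at~$s$ is not neutral, then $\phi(s) \le -1$.
\end{lemma}

\begin{proof}
As $\phi$ is an integer, it suffices to show that $\phi < 0$.

First let $r < R$. Then the last three terms of~\eqref{E:phi2}, taken with their signs, are nonpositive. If $T \ge 1$, then so is the first, and $\phi = 0$ would force $r = t$, $R = t+1$ and $N = R+T \le 2t+1$, which is impossible. If $T = t = 0$, then $\phi = -2r(R-1-r) - R(N-R)$, which vanishes only in states I and~II. If $T = 0$ and $t \ge 1$, then
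\[ \phi \le 2t(t+1-r) - r(m-r). \]
When $r > t$, this is negative because $m-r \ge t > 0$. When $r = t$, it is negative because $m-t \ge g+1 \ge 3$.

Now let $r = R$. If $R = 0$, we are in state~O, so we assume that $R \ge 1$. If $t = 0$, then $\phi = R(R+2-N)$, which is negative except in state~III. For the remaining cases we use that \eqref{E:phi1} is increasing in $T \ge 0$. If $1 \le t < R$, put $x = R-t$ and $y = N-R-t$. Then $x, y \ge 1$ and $x+y = N-2t \ge 4$, so $xy \ge 3$. Taking $T = t$ gives
\[ \phi \le 2 - 2(t-1)(x-1) - xy < 0. \]
If $t = R$, then $T \le t-1$, and taking $T = t-1$ gives $\phi \le 2t+3-N < 0$.
\end{proof}

For a type $(a,b)$, let $n_1$, $n_2$ and~$n_3$ be the measures of the sets of $s > 0$ at which the state is I, II and~III. Let $\sigma$ be the measure of the set where the state is not neutral. These are nonnegative integers. Since $r$ and~$R$ are nonincreasing in~$s$, states II and~III cannot both occur, so $n_2 n_3 = 0$. Integrating $[a]_s$ and~$[b]_s$ gives
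\begin{equation} \label{E:shape}
\begin{aligned}
 a &= -n_1 (1,\dots,1) - n_3 (1,\dots,1,0) + O(\sigma), \\
 b &= -(n_1+n_2)(1,\dots,1) - n_3 (1,\dots,1,0,0) + O(\sigma),
\end{aligned}
\end{equation}
and so by~\eqref{E:sumb},
\begin{equation} \label{E:length}
 2N(n_1+n_2) + 2(N-2) n_3 = L + O(1+\sigma).
\end{equation}
If $n_1 > 0$, then all $a_i$ and~$b_j$ are at most~$-n_1$. In particular, $n_1 \le L/4$ in all cases.

\begin{corollary} \label{C:sum}
Uniformly in $n \ge 0$, the sum of $e^{\Phi(a,b)+\sigma/2}$ over all types with $n_1 = n$ is $O(1)$.
\end{corollary}

\begin{proof}
The function~$\phi$ is bounded, so \eqref{E:layers} and Lemma~\ref{L:inequality} give $\Phi \le -\sigma + O(1)$. By \eqref{E:shape}, \eqref{E:length} and $n_2n_3 = 0$, the number of types with given $n_1$ and~$\sigma$ is bounded by a polynomial in~$\sigma$.
\end{proof}

\section{Proof of the main estimate} \label{S:proof}

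If we ignore the weights, then Lemma~\ref{L:type} and Corollary~\ref{C:sum} bound the integral in~\eqref{E:unfold} by $O(X^m L)$. We now show that the weights save more than a factor~$L$.

Fix $\gamma$ and a module~$\Xi$ that belongs to some good pencil, and let $p \in \calP$. The vectors $v_1$ and~$v_2$ can be chosen to depend only on~$\Xi$, and they are independent modulo~$p$. Since $p \nmid D$, the vectors $\iota_k(\xi_1), \dots, \iota_k(\xi_m)$ form a basis of the annihilator of~$v_k$ in~$\Z_p^N$. So the formula
\begin{equation} \label{E:identify}
 M_k = D^{-2} \sum_{i,j} \iota_k(u_{ij})\, \iota_k(\xi_i)\, \iota_k(\xi_j)^\top \qquad (k = 1,2)
\end{equation}
identifies the space of symmetric $m \times m$ matrices over $\calO/p\calO$ with~$\Omega_p$. It also shows that $\mu_1\mu_2$ is a $p$-adic unit times $\Nm\det(u_{ij})$. To bound a sum of weights from above, we may drop any of the factors~$w_p$, and we may sum over all symmetric matrices $(u_{ij})$ over~$\calO$ in a box. We use the coordinates of the~$u_{ij}$ with respect to $1, \omega$.

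\begin{proof}[Proof of Theorem~\ref{T:main}]
By Corollary~\ref{C:good} and~\eqref{E:unfold}, it suffices to bound the integral of $S(\gamma)$ by $O(X^m L^{-1/22})$. We distinguish four classes of types. In each class we find a value of~$\epsilon$ for Lemma~\ref{L:type}, and then sum using Corollary~\ref{C:sum}.

\smallskip
\emph{Class 1: $\sigma > 4 \log L$.} We take $\epsilon = O(1)$. Since $e^{-\sigma/2} < L^{-2}$ and $n_1 \le L/4$, these types contribute $O(X^m/L)$. From now on, $\sigma \le 4\log L$.

\smallskip
\emph{Class 2: $n_1 \ge L^{1/4}$.} Here $(u_{ij})$ lies in a box of volume $O(V)$ whose sides are all at least~$e^{2n_1}$. We apply Lemma~\ref{L:sieve} and Lemma~\ref{L:mean}\,(2) with the primes $p \in \calP$ up to~$e^{n_1}$; note that $e^{n_1} \le X^{1/4}$. This gives
\[ \epsilon \ll \prod_{p \in \calP,\ p \le e^{n_1}} \Bigl(1 - \frac{19}{8p}\Bigr) \ll \Bigl(\frac{\log L}{n_1}\Bigr)^{19/16}. \]
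Summing over $n_1 \ge L^{1/4}$, we obtain a contribution $O\bigl(X^m L^{-3/64} (\log L)^{19/16}\bigr)$.

\smallskip
\emph{Class 3: $n_1 < L^{1/4}$ and $n_3 = 0$.} By~\eqref{E:shape}, all $a_i$ are $O(L^{1/4})$. So $\Nm\det(u_{ij})$ is a nonzero integer of size $\exp(O(L^{1/4}))$, and it has $O(1)$ prime factors larger than $\exp(L^{1/4})$. By~\eqref{E:factor}, every other prime counted by~$\nu(f)$ divides $\alpha_1\alpha_2$ and so has $w_p = \frac12$. Since $f$ is good,
\[ w(\Pi) \ll 2^{-\nu(f)} \le L^{-5/16}. \]
We can take $\epsilon \ll L^{-5/16}$. Summing over $n_1 < L^{1/4}$ gives $O(X^m L^{-1/16})$.

\smallskip
\emph{Class 4: $n_1 < L^{1/4}$ and $n_3 > 0$.} Then $n_2 = 0$, and \eqref{E:length} gives $n_3 \ge L/(2N)$. In particular, state~III occurs at a regular~$s$. By Lemma~\ref{L:constraints}\,(2), $\xi_i^\top \bar{v} = 0$ for all $i < m$. For $p \in \calP$, the vector~$v_2$ is proportional to~$\iota_1(\bar{v})$, so \eqref{E:identify} gives
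\[ D^2 \alpha_2 = \iota_1(u_{mm}) \bigl(\iota_1(\xi_m)^\top v_2\bigr)^2. \]
The last factor is a unit, for otherwise $v_2$ would be proportional to~$v_1$ modulo~$p$. In the same way, $\alpha_1$ is a fixed unit times $\iota_2(u_{mm})$. Thus $u_{mm} \neq 0$, and fixing $u_{mm}$ modulo~$p$ is the same as fixing $\alpha_1$ and~$\alpha_2$ in~$\Omega_p$.

We fix~$u_{mm}$. By~\eqref{E:shape}, its norm has size $\exp(O(L^{1/4}))$, so the sum of $1/p$ over the primes $p \in \calP$ that divide this norm is $O(1)$. Again by~\eqref{E:shape}, the other entries~$u_{ij}$ range over a box whose sides are all at least $X^{1/(3N)}$. We apply Lemma~\ref{L:sieve} and Lemma~\ref{L:mean}\,(1) with the remaining primes in~$\calP$, and then sum over~$u_{mm}$. This gives $\epsilon \ll (\log L/L)^{11/16}$. Summing over $n_1 < L^{1/4}$, we obtain $O(X^m L^{-7/16} \log L)$.

\smallskip
Since $3/64 > 1/22$, all four contributions are $O(X^m L^{-1/22})$.
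\end{proof}

\section{An application to Jacobians with a rational point of order~$2$} \label{S:torsion}

We first check that Theorem~\ref{T:main} is not explained by local obstructions. The argument follows the one for the full family in~\cite{PS99}.

\begin{proposition} \label{P:els}
Let $q$ be as in Theorem~\ref{T:main}. For large~$X$, there are $\gg X^{2g+1}$ forms~$f$ of degree~$2g$ with $H(f) \le X$ such that $qf$ is squarefree and $C_{qf}$ is everywhere locally soluble.
\end{proposition}

\begin{proof}
Let $p_0$ be large. If $p > p_0$ and $f(x_0,y_0) \notin p\calO$, then $qf$ has a simple root over~$\overline{\F}_p$. By Weil's bound, it takes a nonzero square value on~$\F_p^2$, so $C_{qf}(\Q_p) \neq \emptyset$. This condition on~$f$ has density $1-p^{-2}$. At $\infty$ and at the primes $p \le p_0$, we impose a sign condition and congruence conditions on $f(1,0)$ that make $q(1,0)f(1,0)$ a nonzero square. The forms that satisfy all these conditions up to a bound~$B$ have density at least~$c$, where $c > 0$ does not depend on~$B$.

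For any~$p$, there are $O(X^2/p^2)$ nonzero elements of size $O(X)$ in~$p\calO$, and each is equal to $f(x_0,y_0)$ for $O(X^{2g-1})$ forms~$f$. So the conditions at the primes $p > B$ exclude $O(X^{2g+1}/B)$ forms with $qf$ squarefree. It remains to take $B$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torsion}]
The nonzero points of $J_F[2]$ correspond to the unordered partitions of the roots of~$F$ into two nonempty sets of even size. So if $J_F(\Q)[2] \neq 0$, then either $F$ has a proper factor of even degree over~$\Q$, or $g$ is odd and $F$ is a constant times a product of two conjugate forms over a quadratic field.

If $F = F_1F_2$ with integral forms, then $H(F_1)H(F_2) \ll H(F)$. So the number of forms of degree~$n$ and height at most~$X$ that have a primitive factor of degree~$j$ with height in $[B,2B)$ is
\begin{equation} \label{E:reducible}
 \ll B^{j+1} (X/B)^{n-j+1},
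\end{equation}
and it is zero unless $B \ll X$. In particular, only $O(X^{2g-1} \log X)$ forms of degree~$N$ have a factor of degree~$j$ with $4 \le j \le N/2$.

Next, let $g \ge 3$ and let $F = F_0 U \overline{U} \in \calT_g(X)$, where $U = \sum_{i=0}^{g+1} U_i x^{g+1-i} y^i$ has $U_0 = 1$ and its coefficients generate a quadratic field. (We have $F_0 \neq 0$, since $F$ has no linear factor.) The product of~$F_0$ with any set of distinct roots of $F(x,1)$ is an algebraic integer of size $O(X)$. So the $F_0U_i$ are algebraic integers with conjugates $O(X)$, and the $F_0 U_i \overline{U}_i$ are rational integers of size $O(X)$. There are $O(X^{g+3})$ ways to choose the latter, for $0 \le i \le g+1$, together with the trace of one irrational~$F_0U_i$. These data determine the field and the norms of all the~$F_0U_i$. A quadratic field has $O_\varepsilon(X^\varepsilon)$ ideals of a given norm $O(X^2)$, and each has $O(\log X)$ generators with conjugates $O(X)$, uniformly in the field. So there are $O_\varepsilon(X^{g+3+\varepsilon}) = o(X^{2g+1})$ such forms~$F$.

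All other $F \in \calT_g(X)$ can be written as~$qf$ with $q$ a primitive irreducible quadratic form and $H(f) \ll X$. By~\eqref{E:reducible}, the number of those with $H(q) \ge B$ is $O(X^{2g+1}/B^2)$. In particular, $\#\calT_g(X) \ll X^{2g+1}$. We apply Theorem~\ref{T:main} to the finitely many~$q$ with $H(q) < B$, and then let $B$ tend to infinity. This shows that only $o(X^{2g+1})$ forms in $\calT_g(X)$ have nonempty $2$-Selmer set.

On the other hand, take $q = x^2+y^2$ in Proposition~\ref{P:els}, with $X/2$ in place of~$X$. By~\eqref{E:reducible}, only $O(X^{2g})$ of the forms~$f$ have a linear factor. So $\calT_g(X)$ contains $\gg X^{2g+1}$ forms that give everywhere locally soluble curves. This proves both statements on proportions. Finally, a curve with empty $2$-Selmer set has empty Brauer--Manin set; see \cite[\S\S6--7]{Sto07}.
\end{proof}

\begin{remark}
A section of the fundamental exact sequence of~$C_F$ lifts to some $2$-covering. The section conjecture is known over~$\R$, and a proof over $p$-adic fields is given in the recent preprint~\cite{OAI}. Granting that result, the covering has points everywhere locally. Theorem~\ref{T:torsion} then shows that $100\%$ of our curves have no section, and so satisfy Grothendieck's section conjecture. Nothing else in this paper depends on~\cite{OAI}.
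\end{remark}

\begin{remark} \label{R:limits}
The argument needs a set of primes, with divergent sum of reciprocal probabilities, at which the curve gives fewer descent classes than the ambient torsor. More precisely, it uses that a prime~$p$ divides the resultant with probability of order~$1/p$. In the family of all forms~$F$, the corresponding reduction type has probability of order~$1/p^2$, so the method gives nothing new there. If the curve has a rational Weierstrass point, then its $2$-Selmer set is never empty, and one also has to exclude further points in the class of that point. This is the problem addressed by Selmer group Chabauty~\cite{PS14,Sto17}, and we do not solve it for $100\%$ of the curves of a fixed genus.
\end{remark}

\end{document}
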